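# Low energy levels and phonon revivals of a long quantum anharmonic chain at fixed coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low energy spectrum of a periodic quantum chain of $N$ atoms whose anharmonic bond potential does not depend on $N$. No resonant approximation is made, and there is no expansion in the anharmonicity or in Planck's constant. For smooth convex potentials whose stiffness varies by less than a factor of three, we prove that the levels are labelled by pairs of integer partitions, and we find their energies with an error $O(N^{-3+\varepsilon})$. The only parameters are the second and third order elastic constants of the interacting ground state. This establishes for these chains the finite size spectrum predicted by nonlinear Luttinger liquid theory. It also shows that a single phonon revives periodically up to times almost of order $N^3$.

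Long molecular chains carry vibrational energy by sound waves, whose lifetime is set by anharmonicity. In one dimension this is a singular problem. Phonons moving in the same direction have almost the same speed, so the harmonic levels form nearly degenerate groups that even a weak interaction mixes completely. The classical counterpart is the recurrence found by Fermi, Pasta and Ulam (FPU) [1].

Burin [2] studied the quantum FPU $\alpha$ chain after linearizing the dispersion and discarding all nonresonant terms. He constructed eigenstates of the remaining Hamiltonian, checked their completeness numerically, and found periodic revivals of a single phonon. He left open whether this picture survives the discarded terms.

The resonant Hamiltonian itself is well understood. It is the cut-and-join operator, which Schur functions diagonalize [3,4], and adding cubic dispersion gives the quantum Korteweg–de Vries model [5,6]. Nonlinear Luttinger liquid theory [7–10] predicts much more. The same operator, which is equivalent to free fermions, should give the leading correction to the sound wave spectrum at finite coupling, with a coefficient fixed by the equation of state. This prediction rests on effective field theory and on comparison with Bethe ansatz solutions [9,11]. We know of no proof for a model that is not exactly solvable.

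The closest rigorous results concern gradient fields, of which the path integral of the chain is a continuous time version. Their scaling limit is Gaussian [12], with stiffness given by the Hessian of the free energy [13]. Their third cumulants have been bounded when the stiffness varies by less than a factor of two [14]. The Gaussian limit corresponds to order $1/N$ in the energies, where the levels are still degenerate.

Here we resolve the degeneracy for the full Hamiltonian. We state the model and the results, outline the argument, and give the proofs in the Supplementary Materials.

With unit masses and $\hbar=1$, the Hamiltonian is
$$H=\sum_{j=1}^N\Big[\frac{p_j^2}{2}+W(r_j)\Big],\qquad r_j=x_{j+1}-x_j,\quad x_{N+1}=x_1. \tag{1}$$
The centre of mass is removed. We assume that
$$W\in C^4,\qquad W''',\,W''''\ \text{are bounded},\qquad 0<\kappa_-\le W''\le\kappa_+<3\kappa_- . \tag{2}$$
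The bare potential $r^2/2+\alpha r^3/3$ has no ground state and must be stabilized. One stabilization that satisfies (2) for every $\alpha$ is $W''(r)=1+\frac13\sin 6\alpha r$.

Let $\Omega$ and $E_0$ be the ground state and its energy. Let $e_N(\ell)$ be the ground state energy per atom of the stretched chain, with potential $W(\ell+r)$. The strain modes are $\rho_m=\sum_je^{-2\pi imj/N}r_j$.

We compare the chain with a Fock space of bosons $b_m$, $m\neq0$. Let $\mathcal H_n$ be its subspace on which $\sum_m|m|b_m^\dagger b_m=n$, and put
$$\rho_m^\infty=\sqrt{\frac{\pi|m|}{c}}\,(b_m+b_{-m}^\dagger),\qquad
\widehat V=\frac12\sum_{lm>0}\sqrt{|lm(l+m)|}\,\big(b_l^\dagger b_m^\dagger b_{l+m}+\text{h.c.}\big), \tag{3}$$
with $c$ defined below. The operator $\widehat V$ is the sum of two copies of the resonant interaction of Ref. [2], one for each direction of motion.

The diagonalization of one copy is classical [3,4]. It has an orthonormal eigenbasis labelled by partitions $\lambda$. The amplitude on the state with populations $\{\nu_i\}$ is $\chi^\lambda(\{\nu\})/(\prod_i i^{\nu_i}\nu_i!)^{1/2}$, where $\chi^\lambda$ is the character of the symmetric group. The eigenvalue is the content sum $\mathrm{ct}(\lambda)=\sum_{(i,j)\in\lambda}(j-i)$. The integer sequences of Ref. [2] correspond to $\lambda_i=k_{i-1}-k_i$.

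We write $O_*(N^{-a})$ for a quantity whose norm is $O(N^{-a+\varepsilon})$ for every $\varepsilon>0$, at fixed $W$ and fixed quantum numbers. Under assumption (2) we prove three statements.

**1.** The elastic constants $c^2=\lim_N e_N''(0)>0$ and $g=\lim_N e_N'''(0)$ exist.

**2.** Fix $n\ge0$. For large $N$ there is an isometry $T_n$ of $\mathcal H_n$ onto the spectral subspace of $H-E_0$ for the interval $\frac{2\pi c}{N}[n-\frac12,n+\frac12)$, such that
$$T_n^\dagger(H-E_0)T_n=\frac{2\pi cn}{N}+\frac{\gamma}{N^2}\widehat V+O_*(N^{-3}),\qquad \gamma=\Big(\frac\pi c\Big)^{3/2}g. \tag{4}$$
The maps $T_n$ identify the bosons with the physical sound waves: as maps from $\mathcal H_n$ to $\mathcal H_{n'}$,
$$T_{n'}^\dagger\rho_mT_n=\rho_m^\infty+O_*(N^{-1}). \tag{5}$$
In particular, the complete list of low levels, with multiplicities, is
$$E_{\lambda\mu}=E_0+\frac{2\pi c}{N}\big(|\lambda|+|\mu|\big)+\frac{\gamma}{N^2}\big(\mathrm{ct}(\lambda)+\mathrm{ct}(\mu)\big)+O_*(N^{-3}), \tag{6}$$
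where $\lambda$ and $\mu$ run over all partitions.

**3.** Prepare the normalized single phonon state proportional to $\rho_{-n}\Omega$, $n\geq1$. The probability of finding it again at time $t$ is
$$S_n(t)=\frac{\sin^2(\gamma n^2t/2N^2)}{n^2\sin^2(\gamma nt/2N^2)}+\Big(1+\frac{|t|}{N^2}\Big)O_*(N^{-1}), \tag{7}$$
uniformly in $t$. The ratio is read as $1$ where its denominator vanishes.

The exponent $3$ in (6) cannot be raised, as the harmonic frequencies $2\sin(\pi n/N)$ show. For the example following (2), Sec. VIII gives $\gamma=2\pi^{3/2}\alpha+O(\alpha^2)$. The first term is the coupling $\alpha h^{3/2}/\sqrt2$ of Ref. [2], and Eq. (4) supplies its exact replacement. When $\gamma\ne0$ and $n\ge2$, the phonon disappears and returns with period $2\pi N^2/(n|\gamma|)$, for at least $N^{1-\varepsilon}$ periods.

The main obstacle is that the nonresonant terms change the sound velocity. They move each level by order $1/N$, which is $N$ times the splitting we seek. We therefore start from the exact equation of motion. With $L=N(H-E_0)$, it reads
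$$[L,[L,\rho_m]]=4N^2\sin^2\frac{\pi m}{N}\,\Big(c^2\rho_m+\frac{F_m}{N}\Big),\qquad
F_m=N\sum_je^{-2\pi imj/N}\big(W'(r_j)-c^2r_j\big). \tag{8}$$
The central step is to show that, between low energy states, $F_m$ acts as
$$F_m^\infty=\frac g2\sum_{l\ne0,m}\rho_l^\infty\rho_{m-l}^\infty. \tag{9}$$
Sections I–IV prove this for imaginary time correlations. Section V excludes additional low energy states. Section VI converts the correlations into matrix elements between exact eigenspaces. Equation (8) then determines the splitting one level at a time (Sec. VII).

Assumption (2) makes a fixed point map contract in $L^4$. We do not expect the factor of three to be necessary, but larger ratios and unbounded stiffness, including the quartic FPU potential, are not covered. The estimates are also not uniform in $n$, so they say nothing about positive temperature.

In summary, for every potential in the class (2) the resonant Hamiltonian is the true long chain limit at low energy, once its two parameters are taken from the exact equation of state.

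---

# Supplementary Materials

## I. The path integral and its response to a source

The statements are covariant under rescaling of length and energy, so we take $\kappa_++\kappa_-=2$. Then
$$W(r)=\tfrac12r^2+U(r),\qquad |U''|\le\delta<\tfrac12 .$$
Work first at inverse temperature $\beta\ge N$, on $\Lambda=\mathbb Z_N\times(\mathbb R/\beta\mathbb Z)$, with volume $|\Lambda|=N\beta$. Norms $\|\cdot\|_p$ and the bilinear pairing $(\cdot,\cdot)$ refer to the measure $\sum_j\int dt$. Constants $C$ never depend on $N$ or $\beta$.

Plane waves are $e_\xi=e^{i(kj+qt)}$, with $\xi=(k,q)$ and $|k|\le\pi$. Put $\sigma_k=2|\sin(k/2)|$. By the Feynman–Kac formula, the law of the strain field $r$ is a Gaussian measure weighted by $\exp(-\int U(r))$. The Gaussian covariance is the multiplier
$$\Pi(\xi)=\frac{\sigma_k^2}{q^2+\sigma_k^2+\zeta^2},\qquad \Pi(0)=0 .$$
Here $\zeta$ allows for a pinning term $\frac12\zeta^2\sum_j x_j^2$. The estimates of this section are uniform in $\zeta$. Afterwards $\zeta=0$, except in Sec. III.

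We first show that
$$\|\Pi\|_{p\to p}\le2\quad(4/3\le p\le4),\qquad \|\Pi\|_{2\to2}\le1. \tag{10}$$
The argument is that of Ref. [18]. Run the Markov process $z_s$ generated by the Laplacian $\Delta_\Lambda$, started from the uniform measure. It jumps in $j$ and diffuses in $t$. For a trigonometric polynomial $u$, the process $X_s=(e^{(s_0-s)\Delta_\Lambda}u)(z_s)$ is a martingale. Let $Y$ be the integral of $e^{-2\zeta^2(s_0-s)}$ against its purely discontinuous part.

The martingale $2Y-X$ starts with modulus $|X_0|$, and its quadratic variation grows no faster than that of $X$. Under these conditions Burkholder's inequality [19] gives $\|2Y-X\|_p\le(p^*-1)\|X\|_p$, where $p^*=\max(p,p/(p-1))\le4$. Hence $\|Y\|_p\le2\|X\|_p$. Computing the covariation with the martingale of a second test function shows that the map $u\mapsto\mathbb E[Y_{s_0}\mid z_{s_0}]$ has symbol $\int_0^{s_0}2\sigma_k^2e^{-2s(q^2+\sigma_k^2+\zeta^2)}ds$. Letting $s_0\to\infty$ proves the first bound in (10). The second follows from $0\le\Pi\le1$.

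Next we couple all sources through one noise, as in Ref. [15], using preconditioned Langevin dynamics [16]. Let $G(s)$ be the stationary solution of $dG=-G\,ds+\sqrt{2\Pi}\,dB$, where $dB$ is white noise on $\mathbb R\times\Lambda$. Define
$$KX(s)=\int_0^\infty e^{-s'}\Pi X(s-s')\,ds' .$$
Its transpose $K^T$ on stationary processes has $s+s'$ in place of $s-s'$. For a bounded real function $h$, the equation
$$r^h=G+h-KU'(r^h) \tag{11}$$
has a unique stationary square integrable solution, by contraction.

This solution obeys $dr=-(r-h+\Pi U'(r))\,ds+\sqrt{2\Pi}\,dB$. Its law at fixed $s$ is therefore that of $G+h$ weighted by $\exp(-\int U(G+h))$. Indeed, with finitely many frequencies in $\Pi$ this is the invariant law of a gradient diffusion, and the contraction allows the cutoff to be removed. Consequently
$$\mathcal F(h)=-\ln\mathbb E\,e^{-\int U(G+h)}\qquad\text{satisfies}\qquad \mathcal F'(h)\chi=\mathbb E\big(\chi,U'(r^h)\big).$$
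For $h=\Pi\eta$, the field $r^h$ has the law of the chain tilted by $e^{(\eta,r)}$, and
$$\ln\big\langle e^{(\eta,r)}\big\rangle=\tfrac12(\eta,\Pi\eta)-\mathcal F(\Pi\eta)+\mathcal F(0). \tag{12}$$

Let $[X]_p$ be the essential supremum of $\|X(s)\|_p$ over $s$ and the noise. Write $r=r^0$ and $A=U''(r)$. Since $2\delta<1$, the operators
$$R=(1+KA)^{-1},\qquad \tilde R=(1+K^TA)^{-1}$$
are bounded in $[\cdot]_p$ for $4/3\le p\le4$. The difference $v=r^h-r$ satisfies $[v]_4\le C\|h\|_4$, as is seen on the Picard iterates of (11).

Put $Y=U'(r+v)-U'(r)-Av$. Then $v=Rh-RKY$ and $|Y|\le Cv^2$. Taylor's formula and Hölder's inequality give
$$[v-Rh]_2\le C\|h\|_4^2,\qquad \big[Y-\tfrac12U'''(r)(Rh)^2\big]_{4/3}\le C\|h\|_4^3. \tag{13}$$
Moreover $Av+Y=ARh+(1+AK)^{-1}Y$, and the transpose of $(1+AK)^{-1}$ is $\tilde R$. Thus
$$\mathcal F'(h)\chi-\mathcal F'(0)\chi=(\chi,Mh)+\tfrac12B(\chi,h,h)+O\big(\|\chi\|_4\|h\|_4^3\big), \tag{14}$$
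where
$$Mh=\mathbb E[ARh],\qquad B(\chi,h_1,h_2)=\mathbb E\int U'''(r)\,\tilde R\chi\;Rh_1\;Rh_2 .$$

Differentiation under the expectation shows that $\mathcal F$ is $C^4$ along bounded directions. The potential $W(\ell+\cdot)$ satisfies the same hypotheses as $W$, so polarization of (14) gives, for every constant $\ell$,
$$|\mathcal F''''(\ell)[h_1,\dots,h_4]|\le C\prod_i\|h_i\|_4 . \tag{15}$$
The free energy per atom is $e_{N,\beta}(\ell)=\text{const}+\ell^2/2+\mathcal F(\ell)/|\Lambda|$. Its derivatives of orders two to four are therefore uniformly bounded. Hence its derivatives up to order three converge to those of $e_N$ as $\beta\to\infty$.

## II. The response at low frequency

The Hessian $M$ is real, symmetric and translation invariant. Its symbol $M(\xi)$ is thus even, and $|M(\xi)|\le\delta/(1-\delta)<1$. By transposition, also $Mh=\mathbb E[A\tilde Rh]$. Define
$$d(\xi)=1-\Pi(\xi)M(\xi),\qquad a(\xi)=\frac{M(\xi)}{d(\xi)},\qquad Re_\xi=d(\xi)e_\xi w_\xi,\qquad \tilde Re_\xi=d(\xi)e_\xi\tilde w_\xi .$$
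The function $d=(1+\Pi a)^{-1}$ is bounded above and away from zero, and $a$ is even.

For a translation invariant random field write $|X|_p=(\mathbb E|X|^p)^{1/p}$ and $X^\circ=X-\mathbb EX$. The fields $w_\xi,\tilde w_\xi$ are translation invariant, have mean one, and satisfy $|w_\xi|_4+|\tilde w_\xi|_4\le C$. With $J_\xi=Aw_\xi$ and $K_\xi=e_{-\xi}Ke_\xi$,
$$w_\xi=1-K_\xi J_\xi^\circ,\qquad \mathbb EJ_\xi=a(\xi). \tag{16}$$
The same holds for $\tilde w_\xi$ and $\tilde J_\xi=A\tilde w_\xi$, with $K^T$ in place of $K$. We omit the subscript when $\xi=0$. Taking $h$ and $\chi$ constant in (14) gives
$$c_N^2:=e_{N,\beta}''(0)=1+a(0)\ge\frac{1-2\delta}{1-\delta},\qquad g_N:=e_{N,\beta}'''(0)=\mathbb E[U'''(r)\tilde ww^2]. \tag{17}$$

We claim that, for $k\neq0$,
$$|w_\xi-w|_2+|\tilde w_\xi-\tilde w|_2\le C|\xi|\sqrt{\ln N},\qquad |a(\xi)-a(0)|\le C|\xi|^2\ln N. \tag{18}$$
The second bound excludes a term of order $|\xi|$, which would compete with $\widehat V$ in (4). The variance method used below comes from stochastic homogenization [17]. Regularity of averaged symbols for independent coefficients is studied in Ref. [20].

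*Variance bound.* Shift the noise by $\theta\in L^2(\mathbb R\times\Lambda)$, and mark the resulting fields by a superscript $\theta$. Then $[G^\theta-G]_2\le\|\theta\|$. Contraction in (11) gives $[A^\theta-A]_2\le C\|\theta\|$. Since
$$(1+AK)(J^\theta-J)=(A^\theta-A)w^\theta,\qquad [w^\theta]_4\le C|\Lambda|^{1/4},$$
we have $[J^\theta-J]_{4/3}\le C|\Lambda|^{1/4}\|\theta\|$. So $(e_{\xi'},J)$ changes by at most $C|\Lambda|^{1/2}\|\theta\|$.

The Gaussian Poincaré inequality bounds the variance by the square of this Lipschitz constant [21]. Hence
$$\mathbb E|(e_{\xi'},J^\circ)|^2\le C|\Lambda|\qquad\text{for every }\xi'. \tag{19}$$
The same proof applies to $\tilde J$.

*Symbol bound.* We may assume $|\xi|\le1$, since otherwise (18) is trivial. Away from the origin, derivatives of $\Pi$ of order $i=1,2$ are bounded by $C|\xi'|^{-i}$. Use Taylor's formula for $|\xi'|\ge2|\xi|$, and $0\le\Pi\le1$ otherwise. This gives
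$$|\Pi(\xi'\pm\xi)-\Pi(\xi')|^2+|\Pi(\xi'+\xi)+\Pi(\xi'-\xi)-2\Pi(\xi')|\le\frac{C|\xi|^2}{|\xi|^2+|\xi'|^2}.$$
Because $|\xi|\ge1/N\ge1/\beta$, applying $|\Lambda|^{-1}\sum_{\xi'}$ to the right side gives at most $C|\xi|^2\ln N$. By (19) and Parseval's identity,
$$|(K_\xi-K)J^\circ|_2^2+|(K_\xi-K)^T\tilde J^\circ|_2^2+\big|\mathbb E[\tilde J^\circ(K_\xi+K_{-\xi}-2K)J^\circ]\big|\le C|\xi|^2\ln N. \tag{20}$$

*Proof of (18).* Equation (16) gives
$$w_\xi-w=-K_\xi\big(A(w_\xi-w)\big)^\circ-(K_\xi-K)J^\circ .$$
The first term on the right has norm at most $\delta|w_\xi-w|_2$. This proves the first bound for $w_\xi$, and $\tilde w_\xi$ is treated in the same way.

Now evaluate $\mathbb E[A\tilde ww_\xi]$ twice, substituting (16) once for $w_\xi$ and once for $\tilde w$. The result is
$$a(\xi)-a(0)=-\mathbb E\big[\tilde J^\circ(K_\xi-K)J_\xi^\circ\big].$$
Replacing $J_\xi$ by $J$ costs $O(|\xi|^2\ln N)$, by (20) and the first bound. Since $a$ is even, we may average over $\pm\xi$. The last term of (20) then proves the second bound.

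## III. Convergence of the elastic constants

We prove statement 1 in the stronger form
$$e_N''(0)=c^2+O_*(N^{-2}),\qquad e_N'''(0)=g+O_*(N^{-1}). \tag{21}$$
We compare rings of lengths $N\le N'\le\beta$ by adding weak pinning, a standard device in homogenization [17].

*Effect of pinning.* Let $e^\zeta$ be the pinned free energy per atom of either ring. By (12), the strain covariance is $\Pi-\Pi^2M$. Therefore
$$\frac{\partial e^\zeta}{\partial\zeta^2}=\tfrac12\langle x_j^2\rangle=\frac1{2|\Lambda|}\sum_{\xi:\,k\ne0}\frac{\Pi-\Pi^2M}{\sigma_k^2}.$$
Only $M$ depends on the stretch $\ell$, and $|\partial_\ell^2M(\xi)|\le C$ by (15). For $\zeta\le1$, the second $\ell$ derivative of this expression is thus at most
$$C|\Lambda|^{-1}\sum_{\xi:\,k\ne0}(q^2+\sigma_k^2+\zeta^2)^{-1}\le C\ln(2/\zeta).$$
Integration gives, for either ring,
$$|\partial_\ell^2(e^\zeta-e^0)|\le C\zeta^2\ln(2/\zeta). \tag{22}$$

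*Comparison of pinned rings.* Restore the centre of mass, which decouples. On each ring run the ordinary Langevin equation
$$\partial_sx_j=\partial_t^2x_j-\zeta^2x_j+W'(\ell+r_j)-W'(\ell+r_{j-1})+\sqrt2\,\dot B_j .$$
Use the same noise on the sites $|j|\le N/3$. Both flows contract at rate $\zeta^2$, so they have jointly stationary solutions with the required path measures as marginals.

On these sites the difference $y_j$ of the two solutions obeys a linear equation without noise, with bond coefficients in $[\frac12,\frac32]$. Put
$$I_i=\mathbb E\Big[\zeta^2\sum_{|j|\le i}y_j^2+\sum_{-i\le j<i}(y_{j+1}-y_j)^2\Big].$$
Multiply the equation by $y_j$, sum over $|j|\le i$, and average over $t$ and the noise. The $s$ derivative drops out and the $t$ derivative has a favourable sign. Bounding the two boundary terms gives $I_i\le C\zeta^{-1}(I_{i+1}-I_{i-1})$. Hence $I_{i+1}\ge(1+\zeta/C)I_{i-1}$.

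Both fields have mean zero. By the Brascamp–Lieb inequality [22], their variances are at most that of an uncoupled oscillator of frequency $\zeta$, which is at most $C/\zeta$ when $\zeta\geq1/N$. Iterating up to $i\approx N/4$ yields
$$I_1\le CN\zeta^{-1}e^{-\zeta N/C}.$$

Choose $\zeta=N^{-1}\ln^2N$. Since $\partial_\ell e^\zeta=\langle W'(\ell+r_0)\rangle$, the first derivatives for the two rings differ by $O(N^{-6})$, uniformly in $\ell$. Landau's inequality $\|u'\|_\infty^2\le2\|u\|_\infty\|u''\|_\infty$ shows that the second derivatives differ by $O(N^{-3})$. Use (22) and let $\beta\to\infty$:
$$\sup_{N'\ge N}\|e_N''-e_{N'}''\|_\infty\le CN^{-2}\ln^5N .$$
A second use of Landau's inequality, with the bound on fourth derivatives, controls the third derivatives. This proves (21).

## IV. Correlations in imaginary time

A *source* is a real function $f(y,\tau)=\sum_{m\ne0}f_m(\tau)e^{2\pi imy}$ with finitely many nonzero $f_m$, all smooth and compactly supported. Fix a smooth probability density $\chi_0$ supported in $(-\frac12,\frac12)$. Define
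$$\rho(f)=\sum_m\int f_m(\tau)\rho_{-m}(N\tau)\,d\tau,\qquad O(\chi_0)=\int\chi_0(\tau)O(N\tau)\,d\tau,$$
$$u_m(\tau)=\frac{\pi|m|}{c}\int e^{-2\pi c|m||\tau-\tau'|}f_m(\tau')\,d\tau' .$$
Let $\langle\cdot\rangle_f$ be the ground state path average tilted by $e^{\rho(f)}$. We show that, for $m\neq0$,
$$\begin{aligned}
\ln\langle e^{\rho(f)}\rangle&=\tfrac12\sum_l\int f_{-l}u_l+O_*(N^{-1}),\\
\langle\rho_m(\chi_0)\rangle_f&=\int\chi_0u_m+O_*(N^{-1}),\\
\langle F_m(\chi_0)\rangle_f&=\frac g2\sum_l\int\chi_0u_lu_{m-l}+O_*(N^{-1}).
\end{aligned} \tag{23}$$
The errors are uniform when $f$ is a sum of arbitrary time translates of two fixed sources.

Take $\beta$ large and set
$$\eta=N^{-1}f(j/N,t/N),\qquad h=\Pi\eta,\qquad \chi=e^{-2\pi imj/N}\chi_0(t/N).$$
Then $\rho(f)=(\eta,r)$, $\rho_m(\chi_0)=N^{-1}(\chi,r)$ and $F_m(\chi_0)=(\chi,W'(r)-c^2r)$. Write $h=\sum_\xi h_\xi e_\xi$. Scaling and (10) give, for $i=0,1,2$,
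$$\|h\|_4\le CN^{-1/2},\qquad \||\xi|^i\eta\|_2\le CN^{-i},\qquad \sum_\xi|\xi|^i|h_\xi|\le CN^{-1-i},$$
$$\|\chi\|_4\le CN^{1/2},\qquad \||\xi|^i\chi\|_2\le CN^{1-i},\qquad |(\chi,e_\xi)|\le CN^2 .$$
These bounds have the stated uniformity. Put $d_*=(1+a(0)\Pi)^{-1}$. By (18), $|d-d_*|\le C\min(1,|\xi|^2\ln N)$.

*First line of (23).* Integrate (14) from $0$ to $h$ and insert the result in (12). The linear term vanishes because $h$ has no $k=0$ component. Also $|B(h,h,h)|\le C\|h\|_2\|h\|_4^2\le C/N$. We obtain $\frac12(\eta,d_*h)+O_*(N^{-1})$.

*Second line.* By (13), $\mathbb Er^h=d\,h+O(N^{-1})$ in $L^2$. We obtain $N^{-1}(\chi,d_*h)+O_*(N^{-1})$.

*Third line.* Equation (11) gives $\mathbb Er^h=h-\Pi\,\mathbb EU'(r^h)$. With $\chi_*=(1+a(0)\Pi)\chi$, it follows that
$$\mathbb E\big(\chi,W'(r^h)-c_N^2r^h\big)=\mathcal F'(h)\chi_*-a(0)(\chi,h).$$
Apply (14), noting that $\mathcal F'(0)\chi_*=0$. The remainder is $O(N^{1/2}N^{-3/2})$. The terms linear in $h$ combine into the multiplier
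$$M/d_*-a(0)=d\,\big(a-a(0)\big).$$
By (18), they contribute at most $C\ln N\,\||\xi|^2\chi\|_2\|h\|_2=O_*(N^{-1})$.

For the quadratic term, put $\xi_0=-\xi_1-\xi_2$. Then
$$B(\chi_*,h,h)=\sum_{\xi_1,\xi_2}h_{\xi_1}h_{\xi_2}(\chi_*,e_{-\xi_0})\,d(\xi_0)d(\xi_1)d(\xi_2)\,\mathbb E\big[U'''(r)\tilde w_{\xi_0}w_{\xi_1}w_{\xi_2}\big].$$
All three wave numbers are nonzero. Replace each $d$ by $d_*$ and the expectation by $g_N$. By (17), (18) and Hölder's inequality with exponents $2,4,4$, this changes their product by at most $C(|\xi_1|+|\xi_2|)\sqrt{\ln N}$. The total error is $O_*(N^2N^{-1}N^{-2})$. Hence
$$\mathbb E\big(\chi,W'(r^h)-c_N^2r^h\big)=\frac{g_N}2\int\chi\,(d_*h)^2+O_*(N^{-1}).$$

Finally let $\beta\to\infty$. The symbol $d_*\Pi=\sigma_k^2/(q^2+c_N^2\sigma_k^2)$ has kernel $(N\sigma_k/2c_N)e^{-c_NN\sigma_k|\tau|}$ in the variable $\tau$. By (21), the Fourier components of $Nd_*h$ are therefore $u_m+O_*(N^{-2})$. Replacing $g_N$ by $g$ costs $O_*(N^{-1})$. Replacing $c_N^2$ by $c^2$ on the left costs $N(c_N^2-c^2)\langle\rho_m(\chi_0)\rangle_f=O_*(N^{-1})$. This proves (23).

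We now restate (23) in terms of vectors. For a source supported in $\tau>0$, put
$$\Psi_f(x)=\Omega(x)\,\big\langle e^{\rho(f)}\,\big|\,x(0)=x\big\rangle,\qquad
\overline O=\int\chi_0(\tau)\,e^{-(1+\tau)L}Oe^{-(1-\tau)L}\,d\tau .$$
Applying $e^{-L}$ to $\Psi_f$ translates $f$ by one unit of time. A superscript $\infty$ denotes the corresponding Fock space objects, built from (3), (9) and
$$L^\infty=\omega\sum_m|m|b_m^\dagger b_m,\qquad\omega=2\pi c .$$

The main terms of (23) are exactly the Gaussian expectations in that theory. The Markov property therefore gives, uniformly in integers $i,i'\ge0$ and for $O=\rho_m$ or $F_m$,
$$\begin{aligned}
\langle\Psi_f|e^{-iL}|\Psi_{f'}\rangle&=\langle\Psi_f|e^{-iL}|\Psi_{f'}\rangle^\infty+O_*(N^{-1}),\\
\langle\Psi_f|e^{-iL}\,\overline O\,e^{-i'L}|\Psi_{f'}\rangle&=\langle\Psi_f|e^{-iL}\,\overline O\,e^{-i'L}|\Psi_{f'}\rangle^\infty+O_*(N^{-1}).
\end{aligned} \tag{24}$$
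Here $e^{-iL}$ is the $i$-th power of $e^{-L}$. The second line is (23) for the source $f(y,-\tau-1-i)+f'(y,\tau-1-i')$.

Each $\Psi_f^\infty$ is a positive multiple of the coherent state $\exp(\sum_m z_mb_m^\dagger)|0\rangle$, with $z_m=\sqrt{\pi|m|/c}\int f_me^{-\omega|m|\tau}d\tau$. Let $\mathcal S$ be the following countable family of sources. Take products of a real trigonometric polynomial with rational coefficients and zero mean, and a smooth probability density supported in $(0,1/i)$, one density for each $i\geq1$. Include their positive integer time translates.

The resulting vectors $z$ are dense among those with $z_{-m}=\bar z_m$. A holomorphic polynomial that vanishes on this set is zero. Hence the $\Psi_f^\infty$, $f\in\mathcal S$, span a dense subspace of Fock space.

## V. Absence of additional low energy states

We claim that no sequence of unit vectors $\psi_N$, $N\to\infty$, can satisfy both
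$$\langle\psi_N|L|\psi_N\rangle\le E\qquad\text{and}\qquad\langle\Psi_f|\psi_N\rangle\to0\quad\text{for all }f\in\mathcal S. \tag{25}$$

Let $\Omega_0$ be the ground state of the harmonic chain with stiffness $\kappa_-$. The ratio $\Omega/\Omega_0$ is a limit of multiples of averages of $\exp[-\int\sum_j(W-\kappa_-r_j^2/2)\,dt]$ over Gaussian paths that depend affinely on the starting point. It is therefore log-concave, by Prékopa's theorem, as in Ref. [22]. It follows that
$$\operatorname{Hess}(-\ln\Omega^2)\ge2\sqrt{\kappa_-}\,(-\Delta)^{1/2}\ge(-\Delta)^{1/2}, \tag{26}$$
where $-\Delta$ is the lattice Laplacian, with eigenvalues $\sigma_k^2$.

A probability measure whose potential has Hessian at least $b$ satisfies the Poincaré inequality with constant $1/b$ and the logarithmic Sobolev inequality with constant $2/b$. Its centred linear functionals $X$ satisfy $\langle e^X\rangle\le e^{|\nabla X|^2/2b}$ [23].

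Suppose (25) holds. Write $\psi_N=\varphi\Omega$, and let brackets denote averages over $\Omega^2$. Then $\langle|\varphi|^2\rangle=1$ and $\langle|\nabla\varphi|^2\rangle\le2E/N$. The Jensen and logarithmic Sobolev inequalities give
$$\ln\langle|\varphi|\rangle\ge-\tfrac12\langle|\varphi|^2\ln|\varphi|^2\rangle\ge-CE. \tag{27}$$

Fix $m_0$ and let $y=(\operatorname{Re}\rho_m,\operatorname{Im}\rho_m)_{1\le m\le m_0}$. These linear coordinates have orthogonal gradients, with lengths of order $N^{-1/2}$. Apply the Poincaré inequality at fixed $y$, where (26) gives $b\ge m_0/N$:
$$\big\langle|\varphi-\langle\varphi\,|\,y\rangle|^2\big\rangle\le 2E/m_0 . \tag{28}$$

Let $\Theta_N(y)$ be the marginal density of $\varphi\Omega^2$. We show that $\Theta_N\to0$ in $L^1$, allowing constants to depend on $m_0$ and $E$.

Let $\partial$ be the derivative along a unit vector among these modes. The vector $\partial\Omega$ is orthogonal to $\Omega$, and
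$$\langle\partial\Omega|H-E_0|\partial\Omega\rangle=\tfrac12\Big\langle\partial^2\sum_jW(r_j)\Big\rangle\le CN^{-2}.$$
By (26) the gap is at least $1/N$, so $\|\partial\Omega\|^2\le C/N$. Differentiating $\varphi\Omega^2$ now shows that $\|\nabla_y\Theta_N\|_1\le C$. Also $\langle e^{\theta\cdot y}\rangle\le e^{C|\theta|^2}$, so the $|\Theta_N|$ have uniformly bounded exponential moments. The family $\Theta_N$ is thus precompact in $L^1$.

For rational $\theta$, choose $f\in\mathcal S$ so that $\rho(f)$ is an average of $\theta\cdot y(N\tau)$ over $0<\tau<1/i$. We have
$$\big\langle(\theta\cdot y(N\tau)-\theta\cdot y(0))^2\big\rangle\le\tau N|\nabla(\theta\cdot y)|^2\le C\tau .$$
Together with the exponential moments, this gives $\|\Psi_f-e^{\theta\cdot y}\Omega\|\le Ci^{-1/4}$, uniformly in $N$. So (25) implies $\int e^{\theta\cdot y}\Theta_N\to0$. Every limit point of $\Theta_N$ therefore has zero Laplace transform and vanishes.

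Since $\|\Theta_N\|_1=\langle|\langle\varphi\,|\,y\rangle|\rangle$, Eq. (28) gives $\limsup\langle|\varphi|\rangle\le(2E/m_0)^{1/2}$. For large $m_0$ this contradicts (27), which proves the claim.

Now take $D$ orthonormal eigenvectors of $L$ whose eigenvalues tend to $E$ along some sequence of $N$. Pass to a subsequence on which their overlaps with all $\Psi_f$, $f\in\mathcal S$, converge. By (24), for each fixed linear combination $\psi_N$ the limits equal $\langle\Psi_f^\infty|\psi\rangle$ for a unique Fock vector $\psi$. Translating $f$ shows that $e^{-L^\infty}\psi=e^{-E}\psi$. By the claim, the map from combinations to vectors $\psi$ is injective. Hence $E=\omega n$ for some $n$, and $D\le\dim\mathcal H_n$.

Let $P_n$ be the spectral projector of $L$ for $\omega[n-\frac12,n+\frac12)$. We have proved that, for large $N$,
$$\|(L-\omega n)P_n\|=o(1),\qquad \operatorname{rank}P_n\le\dim\mathcal H_n. \tag{29}$$

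## VI. Matrix elements between the exact levels

We have $|\rho_m|+|F_m|/N\le C(N\sum_j r_j^2)^{1/2}$ and $\sum_j r_j^2\le C(L+N)$. Therefore $\|\overline O\|\le CN^2$ for $O=\rho_m,F_m$. The operators $\overline O^{\,\infty}$ are bounded, because the blocks of $O^\infty$ grow only polynomially with the levels.

Since $\overline F_m$ may be large, we need a very accurate approximation to $P_n$. For a polynomial $Q$, let $\|Q\|_1$ be the sum of the moduli of its coefficients. We construct, for each $\varepsilon>0$ and all large $N$, a polynomial with
$$\|Q(e^{-L})-P_n\|\le N^{-3},\qquad\|Q(e^{-L^\infty})-P_n^\infty\|\le N^{-3},\qquad\|Q\|_1\le CN^\varepsilon. \tag{30}$$

Put $z_i=e^{-\omega i}$. For integers $n_1>n$ and $l\geq1$, let
$$Q_0(z)=\Big(\frac z{z_n}\Big)^l\prod_{0\le i\le n_1,\ i\ne n}\frac{z-z_i}{z_n-z_i}.$$
With $C_1$ independent of $l$, we have $\|Q_0\|_1\le C_1e^{\omega nl}$, and $|Q_0|\le\vartheta:=C_1e^{-\omega(n_1-n)l}$ on $[0,z_{n_1}]$. By (29), $\|Q_0(e^{-L})-P_n\|\le\vartheta$ for large $N$. The same bound holds in Fock space.

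Take $l$ so large that $8\vartheta<1$, and apply the standard majority polynomial
$$Q=\sum_{i=D+1}^{2D+1}\binom{2D+1}{i}Q_0^i(1-Q_0)^{2D+1-i}.$$
Its error is at most $2(8\vartheta)^D$, and $\|Q\|_1\le(1+2\|Q_0\|_1)^{2D+1}$. Choose the least $D$ that makes the error at most $N^{-3}$. Then $\|Q\|_1\le CN^{\varepsilon'}$, where
$$\varepsilon'=\frac{6\ln(1+2\|Q_0\|_1)}{\ln(1/8\vartheta)},\qquad\limsup_{l\to\infty}\varepsilon'\le\frac{6n}{n_1-n}.$$
Taking first $n_1$ and then $l$ large proves (30).

Sum (24) against the coefficients of these polynomials. Since $\varepsilon$ is arbitrary, both $\langle\Psi_f|P_n|\Psi_{f'}\rangle$ and $\langle\Psi_f|P_{n'}\overline OP_n|\Psi_{f'}\rangle$ equal their Fock space values up to $O_*(N^{-1})$.

Choose sources $f_i$ such that the vectors $P_n^\infty\Psi_{f_i}^\infty$ form a basis of $\mathcal H_n$. The linear map $T:P_n^\infty\Psi_{f_i}^\infty\mapsto P_n\Psi_{f_i}$ satisfies $T^\dagger T=1+O_*(N^{-1})$. By the rank bound in (29), it is onto the range of $P_n$. Thus $T_n=T(T^\dagger T)^{-1/2}$ is an isometry onto that range, with $T_0|0\rangle=\Omega$. For $O=\rho_m,F_m$,
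$$T_{n'}^\dagger\overline OT_n=s_{n'n}P_{n'}^\infty O^\infty P_n^\infty+O_*(N^{-1}), \tag{31}$$
where $s_{n'n}=\int\chi_0(\tau)e^{-(1+\tau)\omega n'-(1-\tau)\omega n}d\tau>0$.

## VII. Splitting of the levels

Define $Z_n=N(T_n^\dagger LT_n-\omega n)$. Then $Z_0=0$, and $\|Z_n\|=o(N)$ by (29). Equation (4) is the assertion
$$Z_n=\gamma\widehat V+O_*(N^{-1}). \tag{32}$$
Assume it for all levels below $n'\ge1$. For $0<|m|\le n'$ and $n=n'-|m|$, set
$$X_m=s_{n'n}^{-1}T_{n'}^\dagger\overline\rho_{-m}T_n,\qquad Y_m=s_{n'n}^{-1}T_{n'}^\dagger\overline F_{-m}T_n .$$

We first evaluate these maps by (31). Take $m>0$, the other sign being symmetric. Every term of $F_{-m}^\infty$ raises the total wave number by $m$. To raise the level by $m$ as well, it must leave the level of the left moving phonons unchanged. The surviving terms are
$$\frac{\pi g}{2c}\Big[\sum_{0<l<m}\sqrt{l(m-l)}\,b_l^\dagger b_{m-l}^\dagger+2\sum_{l>0}\sqrt{l(l+m)}\,b_{l+m}^\dagger b_l\Big].$$
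By (3), the bracket equals $2m^{-1/2}[\widehat V,b_m^\dagger]$. Hence
$$X_m=\sqrt{\frac{\pi|m|}c}\,b_m^\dagger+O_*(N^{-1}),\qquad Y_m=\frac{\pi g}{c\sqrt{|m|}}\,[\widehat V,b_m^\dagger]+O_*(N^{-1}). \tag{33}$$

Equation (8) is the Fourier transform of $\ddot r_j=W'(r_{j+1})-2W'(r_j)+W'(r_{j-1})$. It remains valid for the barred operators, since the bar commutes with $[L,\cdot\,]$. Write $\mathcal DX=Z_{n'}X-XZ_n$. Between the levels $n$ and $n'$, Eq. (8) becomes
$$\Big(\omega|m|+\frac{\mathcal D}N\Big)^2X_m=\big((2\pi m)^2+O(N^{-2})\big)\Big(c^2X_m+\frac{Y_m}N\Big).$$
The leading terms cancel, leaving
$$\Big(2\omega|m|+\frac{\mathcal D}N\Big)\mathcal DX_m=(2\pi m)^2Y_m+O(N^{-1}). \tag{34}$$

Since $\|\mathcal D\|/N\to0$, this gives $\mathcal DX_m=O(1)$. By the induction hypothesis, $Z_{n'}X_m=O(1)$. The ranges of the operators $b_m^\dagger$ span $\mathcal H_{n'}$, so by (33) the row of maps $(X_m)$ has a uniformly bounded right inverse. Therefore $Z_{n'}=O(1)$.

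We may now drop $\mathcal D/N$ in (34), at a cost $O(N^{-1})$. This gives $\mathcal DX_m=(\pi|m|/c)Y_m+O(N^{-1})$. With (33), it reads
$$(Z_{n'}-\gamma\widehat V)\,b_m^\dagger=b_m^\dagger\,(Z_n-\gamma\widehat V)+O_*(N^{-1}).$$
The right side is $O_*(N^{-1})$, and the ranges of the $b_m^\dagger$ span $\mathcal H_{n'}$. This proves (32), and with it (4) and (6).

Finally, $L=\omega n+O(N^{-1})$ on the range of $P_n$. On each block the bar operation is therefore multiplication by $s_{n'n}$, up to a relative error $O(N^{-1})$. Thus (31) implies (5), and statement 2 is proved.

## VIII. The single phonon state and weak anharmonicity

By (5),
$$P_n\rho_{-n}\Omega=\sqrt{\pi n/c}\;T_nb_n^\dagger|0\rangle+O_*(N^{-1}).$$
To control the remaining part, use the exact sum rule
$$\langle\Omega|\rho_nL\rho_{-n}|\Omega\rangle=2N^2\sin^2(\pi n/N)=2\pi^2n^2+O(N^{-2}).$$
The range of $P_n$ contributes $\omega n\cdot\pi n/c=2\pi^2n^2$, up to $O_*(N^{-1})$. The vector $\rho_{-n}\Omega$ is orthogonal to $\Omega$, and $L\ge\omega/2$ on the complement of $\Omega$. Its squared norm outside the range of $P_n$ is therefore $O_*(N^{-1})$.

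By (4) and Duhamel's formula, the survival amplitude is, apart from a phase,
$$\langle0|b_ne^{-i\gamma t\widehat V/N^2}b_n^\dagger|0\rangle+(1+|t|/N^2)\,O_*(N^{-1}).$$
The first term is the amplitude computed in Ref. [2]. The character of an $n$-cycle equals $\pm1$ on the hooks $(n-l,1^l)$, $0\le l<n$, and vanishes on all other partitions [4]. These hooks have content sums $n(n-1-2l)/2$, and each carries weight $1/n$. Summing the geometric series proves (7).

It remains to justify the small $\alpha$ value of $\gamma$. In this paragraph constants depend only on $\delta$. Since $K$ annihilates constants, (11) gives $|r|_2\le|G|_2/(1-\delta)\le C$. For the same reason $w-1=-RK\big(A-U''(0)\big)$. Hence $|w-1|_2\le C\|W'''\|_\infty$, and likewise for $\tilde w$. Inserting these bounds in (17) gives
$$|c^2-W''(0)|\le C\|W'''\|_\infty,\qquad |g-W'''(0)|\le C\big(\|W'''\|_\infty^2+\|W''''\|_\infty\big).$$
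For $W''=1+\frac13\sin6\alpha r$, it follows that $c=1+O(\alpha)$ and $g=2\alpha+O(\alpha^2)$. Thus $\gamma=2\pi^{3/2}\alpha+O(\alpha^2)$, which is nonzero for every sufficiently small fixed $\alpha\neq0$.
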